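# Nematic liquid crystal flow with point defects

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the simplified Ericksen–Leslie system on the three-dimensional torus, for initial director fields with finitely many hedgehog singularities. Without symmetry or smallness assumptions, we prove that a solution exists for a short time, that it is unique in a natural class, and that the defects persist and are carried by the fluid. The same method gives the law of motion of hedgehogs under the harmonic map heat flow.

## 1. Introduction

The standard mathematical model for the flow of a nematic liquid crystal is the system

$$
\begin{cases}
u_t+u\cdot\nabla u+\nabla\varpi=\nu\Delta u-\operatorname{div}(\nabla d\odot\nabla d),\qquad \operatorname{div}u=0,\\
d_t+u\cdot\nabla d=\tau(d):=\Delta d+|\nabla d|^2d,
\end{cases}\tag{1.1}
$$

which Lin [14] extracted from the theory of Ericksen and Leslie. Here $u$ is the velocity, $\varpi$ the pressure, $\nu>0$ the viscosity, $d$ the $\mathbb S^2$-valued director, and $(\nabla d\odot\nabla d)_{ik}=\partial_id\cdot\partial_kd$.

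In dimension two, global weak solutions were found by Lin, Lin and Wang [15] and by Hong [9]. In dimension three, Lin and Wang [16] constructed them when the initial director lies in a hemisphere. Local solutions are known for regular data [7], for $\nabla d_0$ small in $L^3_{\rm uloc}$ [8], and for $d_0$ small in BMO [23]. For general data of finite energy there are measure-valued solutions [13], in which the elastic stress is relaxed.

This paper is about point defects. By Schoen and Uhlenbeck [22] and Brezis, Coron and Lieb [4], the singularities of an energy minimizing director are isolated, and each has a tangent map $Rx/|x|$ with $R\in O(3)$, called a *hedgehog*. A hedgehog covers the whole sphere, its gradient is not in $L^3$, and it is not small in BMO. It therefore violates the hypotheses of [7, 8, 16, 23]. To our knowledge, it has remained open whether (1.1) can be solved, even for a short time, for general data containing hedgehogs, and how the hedgehogs then move.

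Let $M=\mathbb R^3/\mathbb Z^3$ and $\omega(x)=x/|x|$. Let $\chi$ be a cut-off function with small support, equal to one near $0$. We call $d\colon M\to\mathbb S^2$ *admissible* if there are distinct points $x_1,\dots,x_N$ and matrices $R_j\in O(3)$ such that

$$
d^\sharp:=d-\sum_j\chi(\cdot-x_j)\,R_j\,\omega(\cdot-x_j)\in H^2(M).
$$

We write $L^pX$ for $L^p(0,T;X)$. A distributional solution $(u,d)\in C([0,T];L^2)$ of (1.1) is called *regular* if there are paths $x_j\in H^1(0,T;M)$, distinct at each time, and $R_j\in H^{3/4}(0,T;O(3))$ such that:

- (r₁) $u\in L^\infty H^1\cap L^2L^\infty$ and $d^\sharp\in L^\infty H^2\cap L^2W^{1,\infty}$.
- (r₂) $u_t$, $\nabla^2u$ and $\nabla^3d$ are square integrable on compact subsets of $M\times[0,T]$ that miss the paths.

Our main result is the following.

**Theorem A.** *Let $\nu>0$, let $u_0\in H^1(M)$ be divergence free, and let $d_0$ be admissible. Then there are $T>0$ and a regular solution of (1.1) on $[0,T]$ with initial data $(u_0,d_0)$. Moreover:*

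1. *Two regular solutions with the same initial data agree on their common interval of existence.*
2. *$u\in C([0,T];H^1)$, $d^\sharp\in C([0,T];H^2)$ and $\dot x_j\in L^4(0,T)$.*
3. *The energy is absolutely continuous, and*
$$
\frac{d}{dt}\,\frac12\int_M\big(|u|^2+|\nabla d|^2\big)=-\int_M\big(\nu|\nabla u|^2+|\tau(d)|^2\big).
$$

The next theorem gives the law of motion. Let $\mu_\nu\in(0,1)$ be defined by

$$
\mu_\nu(\mu_\nu+1)=3+\frac1{2\nu}-\sqrt{\Big(1+\frac1{2\nu}\Big)^2+8}.
$$

**Theorem B.** *For the solution in Theorem A and each $0<\gamma<\min\{1/2,\mu_\nu\}$, there is $c\in L^2(0,T)$ such that, for almost every $t$ and for $x$ near $x_j(t)$,*
$$
|u(x,t)-\dot x_j(t)|\le c(t)\,|x-x_j(t)|^\gamma .
$$
*In particular, $\dot x_j(t)=u(x_j(t),t)$.*

**Remark 1.1.** Some comments on these statements are in order.

1. The idea of the proof comes from the work of Roidos and Savas-Halilaj [21] on curve shortening flow through conical points. They regard the linearized flow as a cone differential operator, select a closed extension by means of its indicial roots, and apply maximal regularity. Their model operator is $\partial_r^2+2r^{-1}\partial_r$, with kernel spanned by $1$ and $r^{-1}$, and they keep the constants. Six copies of this operator occur at a hedgehog. For three of them we also keep the constants, which rotate the hedgehog. For the other three we keep $r^{-1}$ and *discard* the constants. This choice lets the defect move and excludes a point force on the fluid.
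2. The coupling between fluid and director has critical order at a defect. It produces a second cone operator, of Stokes type, whose first positive indicial root is $\mu_\nu$.
3. Conical points that translate and rotate appear in Behrndt's work [2] on Lagrangian mean curvature flow. Extensions containing $r^{-1}$ are familiar from point interactions [1].
4. The results are local in time, and collisions of defects are not treated. Uniqueness is asserted only among regular solutions.

Deleting the fluid leaves the harmonic map heat flow $d_t=\tau(d)$. It has global weak solutions by Chen and Struwe [5], and weak solutions need not be unique by Coron [6]. Moving singularities were analysed formally by Pismen and Rubinstein [20], and constructed as axially symmetric travelling waves by Bertsch, Muratov and Primi [3]. We define regular solutions as above, with $u=0$.

**Theorem C.** *For every admissible $d_0$, the harmonic map heat flow has a unique regular solution on a short time interval. For almost every $t$, as $r\to0$,*
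$$
d(x_j+r\omega,t)=R_j\Big(\omega-\frac r2\big(\dot x_j-(\dot x_j\cdot\omega)\omega\big)\Big)+O(r^{3/2}).
$$

Section 2 describes the geometry near a defect, and Section 3 contains the abstract parabolic theory. The two cone operators are studied in Section 4. We solve the linearized system in Section 5 and the nonlinear one in Section 6. The main theorems are proved in Section 7.

## 2. Director fields with point defects

### 2.1. Notation and the elastic stress

Let $P=\{p_1,\dots,p_N\}$ be the set of defects. Let $r$ be a smooth positive function on $M\setminus P$ that equals the distance to $P$ near $P$. Near $p_j$ we use polar coordinates $(r,\omega)$ and write $e^\perp=e-(e\cdot\omega)\omega$. The $L^2$ norm and inner product are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$.

Put $K=\{w\in H^2(M):w|_P=0\}$. The inequalities of Hardy and Sobolev give

$$
\|w/r\|\le C\|w\|_{H^1}\quad(w\in H^1),\qquad 
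\|w/r\|_{H^1}+\|r^{-2}w\|+\sup r^{-1/2}|w|\le C\|w\|_{H^2}\quad(w\in K).
$$

Hence smooth functions of $\omega$ are multipliers on $H^1$ and on $K$.

**Lemma 2.1.** *If $d$ is admissible, then $d^\sharp\in K$ and $\tau(d)\in L^2$. In the sense of distributions on all of $M$,*
$$
\operatorname{div}\big(\nabla d\odot\nabla d-\tfrac12|\nabla d|^2I\big)=(\nabla d)^T\tau(d).\tag{2.1}
$$

*Proof.* Since $|d|=1$, we have $|R_j\omega+d^\sharp(p_j)|=1$ for all $\omega$. Thus $d^\sharp(p_j)=0$. As $R_j\omega$ is harmonic, Hardy's inequality gives $\tau(d)\in L^2$.

Identity (2.1) holds away from $P$. Near $p_j$, the tensor on the left equals
$$-r^{-2}\omega\otimes\omega+O\big(r^{-1}|\nabla d^\sharp|+|\nabla d^\sharp|^2\big).$$
Multiply a test field by a radial cut-off that removes $B_\delta(p_j)$. The error from the first term is $O(\delta)$, because $\int_{\mathbb S^2}\omega=0$. The remaining error is $O(\delta^{1/2})$, because $\nabla d^\sharp\in L^6$. Now let $\delta\to0$. ∎

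After a change of pressure, the elastic force in (1.1) is therefore $-(\nabla d)^T\tau(d)$. This lies in $H^{-1}$ by Hardy's inequality.

### 2.2. The reference field

Fix an admissible $d_0$ with defect set $P$ and matrices $R_j^0$. Approximate $d_0^\sharp$ uniformly by a smooth map vanishing near $P$, add back the singular part, and normalize. This gives a smooth map $n\colon M\setminus P\to\mathbb S^2$ and a number $\rho>0$ such that $|n-d_0|<1$ and $n=R^0_j\omega$ on the disjoint balls $B_{4\rho}(p_j)$. We arrange that $r$ is the distance to $p_j$ on these balls and that $r\ge4\rho$ outside them. Let $\chi_j$ be a radial cut-off supported in $B_{4\rho}(p_j)$ and equal to one on $B_{3\rho}(p_j)$.

Let $E=n^\perp$, with the induced connection $\nabla^E$. For vector fields $u$ and sections $w$ of $E$, put

$$
Bu=u\cdot\nabla n,\qquad Lw=(\nabla^E)^*\nabla^Ew-\sum_j\chi_jr^{-2}w .
$$

Near $p_j$ we have $Bu=R_j^0u^\perp/r$ and $B^*Bu=u^\perp/r^2$. There $-L$ is the linearization of $\tau$ at $n$, and

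$$
L=-\partial_r^2-\frac2r\partial_r+\frac{\Lambda}{r^2}.
$$

Here $\Lambda+2$ is the Hodge Laplacian on tangent fields of $\mathbb S^2$. So $\Lambda$ has the eigenvalues $l(l+1)-2$, $l\ge1$. Its kernel is the orthogonal sum of the fields $R_j^0e^\perp$ and the fields $b\times n$, with $e,b\in\mathbb R^3$.

Since $\Lambda\ge0$, Hardy's inequality shows that the quadratic form $Q_0$ of $L$ satisfies

$$
Q_0(w,w)\ge c\|w\|_{H^1}^2-C\|w\|^2.\tag{2.2}
$$

### 2.3. Moving coordinates

For $a=(a_j)\in\mathbb R^{3N}$, set

$$
X(a)=\tfrac12\sum_j\operatorname{curl}\big(\chi_j\,a_j\times(x-p_j)\big).
$$

This field is divergence free and equals $a_j$ on $B_{3\rho}(p_j)$. Its time-one map $\Phi_a$ preserves volume. If $|a|\le\rho$, then $\Phi_a$ is the translation by $a_j$ on $B_{2\rho}(p_j)$.

We also put $Za=BX(a)$. Near $p_j$ this section is $R_j^0a_j^\perp/r$. Hence $Za\in L^2\setminus H^1$ for $a\ne0$, while $LZa$ is smooth and vanishes near $P$.

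## 3. Maximal regularity for sesquilinear forms

Let $\mathcal A_0$ be a positive definite self-adjoint operator on a Hilbert space $V_0$, and let $V_s=D(\mathcal A_0^{s/2})$ be its Hilbert scale. Let $\mathfrak a$ be a bounded form on $V_1$ such that
$$\operatorname{Re}\mathfrak a(\varphi,\varphi)\ge c\|\varphi\|_1^2-C\|\varphi\|_0^2 .$$
Denote by $\mathcal A$ the associated operator. After adding a constant to $\mathcal A$, we may take $C=0$. We use three classical facts.

- (F1) For $\mathcal G\in L^2V_{-1}$ and $\varphi_0\in V_0$, the problem $\varphi_t+\mathcal A\varphi=\mathcal G$, $\varphi(0)=\varphi_0$, has exactly one solution in $L^2V_1\cap H^1V_{-1}$; see [18].
- (F2) The spaces $D(\mathcal A^\theta)$, $0\le\theta\le1$, form a complex interpolation scale. For $\theta<1/2$ one has $D(\mathcal A^\theta)=D(\mathcal A^{*\theta})=V_{2\theta}$; see [11, 17].
- (F3) If $\mathcal G\in L^2V_0$ and $\varphi_0\in D(\mathcal A^{1/2})$, then the solution belongs to $H^1V_0\cap C([0,T];D(\mathcal A^{1/2}))$ and depends continuously on the data; see [24, 18].

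The space $D(\mathcal A^{1/2})$ need not equal $V_1$. The following criterion is a standard device from the theory of Kato's square root problem; compare [25].

**Lemma 3.1.** *If $\mathfrak a$ is bounded on $V_{1+\varepsilon}\times V_{1-\varepsilon}$ for some $\varepsilon\in(0,1)$, then $D(\mathcal A^{1/2})=V_1$.*

*Proof.* By coercivity, $I-\kappa\mathcal A_0^{-1}\mathcal A$ has norm less than one on $V_1$ for some small $\kappa>0$. It is bounded on $V_{1+\varepsilon}$. By interpolation, its norm on $V_{1+\delta}$ is less than one for small $\delta>0$. Thus $\mathcal A\colon V_{1+\delta}\to V_{\delta-1}$ is an isomorphism.

For $\varphi\in D(\mathcal A)$, duality and (F2) give
$$
\|\mathcal A^{(1+\delta)/2}\varphi\|_0\simeq\|\mathcal A\varphi\|_{\delta-1}\simeq\|\varphi\|_{1+\delta}.
$$
Since $D(\mathcal A)=\mathcal A^{-1}V_0$ is dense in both spaces, $D(\mathcal A^{(1+\delta)/2})=V_{1+\delta}$. Interpolating with $V_0$ proves the claim. ∎

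## 4. Cone operators at a defect

### 4.1. Indicial roots

Let $K^k_\gamma$ be the space of functions on $\mathbb R^3\setminus\{0\}$ with $r^{i-\gamma-3/2}\nabla^iw\in L^2$ for $i\le k$. Elements of $K^2_\gamma$ are $O(r^\gamma)$, and $K^2_{1/2}$ agrees locally with $K$.

We consider second order elliptic systems, and systems of Stokes type, that are homogeneous under dilations. A number $\mu\in\mathbb C$ is a *root* if there is a nonzero solution that is homogeneous of degree $\mu$. In the Stokes case the pressure has degree $\mu-1$. We use the following theorem of Kondrat'ev [12], in the form for Douglis–Nirenberg systems given in [19].

**Theorem 4.1.** *If no root has real part $\gamma$, then the system is an isomorphism $K^2_\gamma\to K^0_{\gamma-2}$. In the Stokes case, the pressure and the prescribed divergence are taken in $K^1_{\gamma-1}$. If the data lie in the spaces for two such weights $\gamma<\gamma'$, then the two solutions differ by a finite sum of solutions built from terms $r^\mu(\log r)^k\phi(\omega)$, where $\mu$ is a root with $\gamma<\operatorname{Re}\mu<\gamma'$.*

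In the next two lemmas, $B_s$ is a ball centred at the vertex of the exact cone.

**Lemma 4.2.** *Let $w\in H^1(B_1)$ solve $Lw=G\in L^2$ in $B_1\setminus\{0\}$.*

(a) *Near the origin, $w=w^0(\omega)+y$ with $w^0\in\ker\Lambda$ and $y\in K^2_{1/2}$. If $G\in H^1$, then $y=O(r^{3/2})$.*

(b) *If $y\in H^2(B_1)$ and $m=\sup_{s\le1}s^{1/2}\|G\|_{L^6(B_s\setminus B_{s/2})}$ is finite, then*
$$
\sup_{B_{1/2}}\big(|y|/r+|\nabla y|\big)\le C\big(m+\|y\|_{H^2(B_1)}\big).
$$

*Proof.* The roots solve $\mu(\mu+1)=l(l+1)-2$. They are $0$, $-1$, and real numbers with $|\mu+\frac12|\ge\frac{\sqrt{17}}2>2$. Separation of variables shows that no logarithms occur.

By Hardy's inequality and interior estimates on dyadic annuli, a cut-off of $w$ lies in $K^2_{-1/2}$. Theorem 4.1 lets us raise the weight to $1/2$. If $G\in H^1$, then $G/r\in L^2$ and we may raise it to $3/2$. This proves (a).

For (b), cut off $y$ and let $m'=m+\|y\|_{H^2(B_1)}$. Split the resulting right-hand side into pieces supported where $r\simeq2^{-i}$. The $i$-th piece has $K^0_{\gamma-2}$ norm at most $Cm'2^{i(\gamma-1)}$. The corresponding solution $y_i$ is the same for all $\gamma\in(0,3/2]$, and $\sum y_i$ converges in $K^2_{1/2}$ to the cut-off of $y$.

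Taking $\gamma=3/4$ and $\gamma=5/4$, we see that the root mean square of $y_i$ on $B_s\setminus B_{s/2}$ is at most
$$Cm's\min\{(2^is)^{1/4},(2^is)^{-1/4}\}.$$
The sum over $i$ is at most $Cm's$. Interior $W^{2,6}$ estimates on the annuli complete the proof. ∎

**Lemma 4.3.** *Let $U\in H^1(B_1)$ be a divergence free weak solution of*
$$
-\nu\Delta U+\nabla\varpi+r^{-2}U^\perp=g\in L^2(B_1).
$$
*Put $\vartheta(r)=\int_{\mathbb S^2}\omega\times U(r\omega)\,d\omega$. If $0<\gamma<\min\{1/2,\mu_\nu\}$, then*
$$
\sup_{B_{1/2}}r^{-\gamma}|U|+\|\vartheta/r\|_{H^1(B_{1/2})}\le C\big(\|g\|_{L^2(B_1)}+\|U\|_{H^1(B_1)}\big).
$$

*Proof.* We compute the roots by expanding in spherical harmonics $Y$ with eigenvalue $\lambda=l(l+1)$. For $l=0$, the field $r^{-2}\omega$ and the constant pressure give the roots $-2$ and $1$.

For $l\ge1$, the homogeneous divergence free fields are spanned by
$$
U_1=r^\mu\,\omega\times\nabla_{\mathbb S^2}Y,\qquad U_2=r^\mu\big(\lambda Y\omega+(\mu+2)\nabla_{\mathbb S^2}Y\big),
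$$
and these two types decouple. The field $U_1$ is a solution when $\mu(\mu+1)=\lambda+1/\nu$. For $U_2$, taking the curl of the equation gives
$$
\nu\big((\mu+1)(\mu+2)-\lambda\big)\big(\mu(\mu-1)-\lambda\big)=(\mu+2)(\mu-1).
$$
In terms of $\eta=\mu(\mu+1)-2$, this reads
$$
\eta^2-(2\lambda-2+1/\nu)\,\eta+\lambda(\lambda-6)=0 .
$$
If $\lambda\ge6$, both solutions $\eta$ are real and nonnegative. If $\lambda=2$, the left side equals $2/\nu$ at $\eta=-2$ and $-8$ at $\eta=0$. So one solution is positive, and the other lies in $(-2,0)$ and yields $\mu_\nu$. Consequently all roots are real, and none lies in $[-1,\mu_\nu)$.

Normalize $\varpi$ to have mean zero. Since $r^{-2}U^\perp\in H^{-1}$, the equation bounds $\varpi$ in $L^2$. Interior estimates place a cut-off of $(U,\varpi)$ in $K^2_{-1/2}\times K^1_{-3/2}$. Theorem 4.1 raises the weight to $\gamma$, which gives the first estimate.

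The pressure drops out of the equation for the radial function $\vartheta$:
$$
-\nu\Delta\vartheta+(2\nu+1)r^{-2}\vartheta=\int_{\mathbb S^2}\omega\times g .
$$
This operator has no roots in $[-2,1]$. Hence $\vartheta\in K^2_{1/2}$ locally, and the second estimate follows. ∎

### 4.2. The closed extension

Let $\mathcal V$ be the space of sections $W=w+Ze$, with $w\in H^1$ and $e\in\mathbb R^{3N}$. Give it the norm $\|W\|_{\mathcal V}=\|w\|_{H^1}+|e|$. For a large constant $\kappa$, define

$$
Q(W,W')=Q_0(w,w')+\langle LZe,w'\rangle+\langle w,LZe'\rangle+\langle LZe,Ze'\rangle+\kappa\langle W,W'\rangle .
$$

This form is symmetric. Indeed, $Ze$ and $Ze'$ have the same homogeneity, so they produce no boundary term in Green's formula.

**Lemma 4.4.** *The following statements hold.*

(a) *$|e|^2\le C\|W\|\,\|W\|_{\mathcal V}$ and $\|r^{-1/4}W\|\le C\|W\|^{3/4}\|W\|_{\mathcal V}^{1/4}$.*

(b) *$Q$ is coercive on $\mathcal V$. The associated self-adjoint operator on $L^2$ is $A=L+\kappa$, where $L$ acts pointwise on $M\setminus P$, with domain*
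$$
D(A)=\Big\{y+\sum_j\chi_j\,b_j\times n+Ze:\ y\in K\text{ a section of }E,\ \ b,e\in\mathbb R^{3N}\Big\}.
$$

(c) *For $\varepsilon=1/8$, the map $B\colon H^{1+\varepsilon}\to D(A^{\varepsilon/2})$ is bounded, and $\|r^{-\varepsilon}W\|\le C\|A^{\varepsilon/2}W\|$.*

*Proof.* (a) Take $\delta=c\|W\|/\|W\|_{\mathcal V}$, with $c$ so small that $\delta\le\rho$. By Hardy's inequality,
$$
\delta^{1/2}|e|\le C\|Ze\|_{L^2(r<\delta)}\le C\big(\|W\|+\delta\|w\|_{H^1}\big)\le C\|W\|.
$$
This is the first estimate. Splitting the integral at $r=\delta$ gives
$$
\|r^{-1/4}W\|\le C\big(\delta^{-1/4}\|W\|+\delta^{3/4}\|w\|_{H^1}+\delta^{1/4}|e|\big)\le C\delta^{-1/4}\|W\|,
$$
which is the second.

(b) Coercivity follows from (2.2) and (a). Testing with $w'\in H^1$ shows that $W\in D(A)$ requires $Lw\in L^2$, and that then $AW=LW+\kappa W$. By Lemma 4.2(a), $w=\sum\chi_jw_j^0+y$ with $y\in K$.

The remaining condition comes from testing with $Ze'$. It is the vanishing of
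$$
\langle Lw,Ze'\rangle-\langle w,LZe'\rangle=\sum_j\int_{\mathbb S^2}w_j^0\cdot R_j^0(e_j')^\perp
$$
for all $e'$; the equality is Green's formula. This holds exactly when each $w_j^0$ has the form $b_j\times n$.

(c) Hardy's inequality gives $B\colon H^1\to L^2$. For $u\in H^2$, put $e=(u(p_j))_j$. Then $u-X(e)\in K$, so $Bu-Ze\in H^1$. Thus $B\colon H^2\to\mathcal V=D(A^{1/2})$ is bounded, and the first claim follows by interpolation.

By (a), multiplication by $r^{-1/4}$ maps the real interpolation space $(L^2,\mathcal V)_{1/4,1}$ into $L^2$. Interpolate with $L^2$, using the parameters $(1/2,2)$. By reiteration, multiplication by $r^{-1/8}$ maps $(L^2,\mathcal V)_{1/8,2}=D(A^{1/16})$ into $L^2$. ∎

## 5. The linearized system

### 5.1. The rotation field

The rotation of a defect will have only $3/4$ of a derivative in time. We therefore spread it out in space. Fix $\psi\in C_c^\infty(1,2)$ with $\int\psi=1$. Let $b=(b_j)\in H^{3/4}(0,\rho^2)$ satisfy $b(0)=0$, and extend it by zero to $t<0$. Near $p_j$, put

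$$
\xi(x,t)=\int b_j(t-r^2s)\,\psi(s)\,ds .\tag{5.1}
$$

Then $\xi$ is radial and $\xi(p_j,t)=b_j(t)$. It vanishes for $r\ge\sqrt t$, so it extends by zero to $M$. Its value at time $t$ depends only on $b|_{[0,t]}$.

**Lemma 5.1.** *The norms of $\xi$ in $L^2H^3\cap H^1H^1$ and in $C([0,\rho^2];H^2)$, and the norm of $\nabla\xi$ in $L^4L^\infty$, are at most $C\|b\|_{H^{3/4}}$.*

*Proof.* Extend $b$ boundedly to $H^{3/4}(\mathbb R)$, keeping it zero for $t<0$. The Fourier transform in time is $\hat\xi(x,\zeta)=\hat b_j(\zeta)\hat\psi(r^2\zeta)$. By scaling,
$$\|\nabla^i\hat\xi\|^2=C_i|\zeta|^{i-3/2}|\hat b_j|^2 .$$
The cases $i=3$ and $i=1$ give the first bound. The second follows by interpolation. The third follows from Agmon's inequality $\|\nabla\xi\|_\infty^2\le C\|\xi\|_{H^2}\|\xi\|_{H^3}$. ∎

### 5.2. Maximal regularity

On the interval $(0,\rho^2)$, we look for $(w,a,u)$ with $W=w-Za\in D(A)$ and

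$$
\begin{cases}
w_t+Lw+B\big(u-X(\dot a)\big)=f,\\
u_t-\nu\Delta u+\nabla\varpi-B^*Lw=h,\qquad\operatorname{div}u=0,\\
(w,a,u)(0)=(w_0,0,u_0).
\end{cases}\tag{5.2}
$$

Write $w=y+\sum\chi_jb_j\times n$ with $y\in K$. With $\xi$ given by (5.1), put

$$
z=w-\xi\times n,\qquad q=(z/r,\nabla z,\nabla\xi),\qquad U=u-X(\dot a).
$$

**Theorem 5.2.** *Let $w_0\in K$ and $f\in L^2H^1$ be sections of $E$. Let $u_0\in H^1$ be divergence free, and let $h\in L^2L^2$. Denote the sum of these four norms by $\mathsf M$. Then (5.2) has exactly one solution with*
$$W\in L^2D(A)\cap H^1L^2,\qquad u\in L^2H^1\cap H^1H^{-1}_{\rm div}.$$
*The following norms are at most $C\mathsf M$:*

(a) *$z$ in $C([0,\rho^2];K)$, $\xi$ in $C([0,\rho^2];H^2)$, $u$ in $C([0,\rho^2];H^1)$, and $Lw$ in $L^\infty L^2$;*

(b) *$b$ in $H^{3/4}$; $z_t$, $\xi_t$ and $\Delta\xi$ in $L^2H^1$; and $u_t$ in $L^2L^2$;*

(c) *$\dot a$ in $L^4$, and $u$ and $q$ in $L^4L^\infty$;*

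(d) *$z$ and $\xi$ in $L^2H^3$, and $u$ in $L^2H^2$, on any fixed compact subset of $M\setminus P$;*

(e) *$r^{-\gamma}U$ in $L^2L^\infty$ near $P$, for $\gamma$ as in Lemma 4.3.*

*Proof. Step 1: the abstract problem.* Put $\hat LW=Lw=AW-\kappa W+LZa$. Then $\hat L-A$ is bounded on $\mathcal V$. Let
$$V_s=D(A^{(1+s)/2})\times H^s_{\rm div},$$
where the subscript denotes divergence free fields. Thus $V_0=\mathcal V\times L^2_{\rm div}$, with the inner product $Q$ on the first factor.

Since $W_t=w_t-BX(\dot a)$, system (5.2) is the evolution equation associated with the form
$$
\mathfrak a\big((W,u),(W',u')\big)=\langle\hat LW+Bu,AW'\rangle+\nu\langle\nabla u,\nabla u'\rangle-\langle\hat LW,Bu'\rangle .
$$
On the diagonal, the terms $\langle Bu,AW\rangle$ and $-\langle AW,Bu\rangle$ cancel in the real part. So $\mathfrak a$ satisfies the hypotheses of Section 3, and (F1) gives existence and uniqueness.

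Take $\varepsilon=1/8$ and $(W,u)\in V_{1+\varepsilon}$. By Lemma 4.4(c), both $\hat LW$ and $Bu$ lie in $D(A^{\varepsilon/2})$. By the same lemma and the fractional Hardy inequality,
$$
|\langle\hat LW,Bu'\rangle|\le C\|r^{-\varepsilon}\hat LW\|\,\|r^{\varepsilon-1}u'\|\le C\|A^{\varepsilon/2}\hat LW\|\,\|u'\|_{H^{1-\varepsilon}} .
$$
Hence $\mathfrak a$ is bounded on $V_{1+\varepsilon}\times V_{1-\varepsilon}$. Lemma 3.1 and (F3) now bound $(W,u)$ in $H^1V_0\cap C([0,\rho^2];V_1)$. This means that we control
$$
w_t\in L^2H^1,\qquad \dot a\in L^2,\qquad u_t\in L^2L^2,
$$
and that $(y,b,u)$ is continuous in time with values in $K\times\mathbb R^{3N}\times H^1$.

The section $W_t-f=-(Lw+Bu)$ is bounded in $L^\infty L^2\cap L^2\mathcal V$, and its $Z$-component is $-\dot a$. By Lemma 4.4(a), $\dot a\in L^4$.

*Step 2: the velocity.* Put $G=f-w_t\in L^2H^1$. At almost every time,
$$
Lw=G-BU,\qquad -\nu\Delta U+\nabla\varpi+B^*BU=g,\tag{5.3}
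$$
where $g=h-u_t+B^*G+\nu\Delta X(\dot a)$ belongs to $L^2L^2$. Lemma 4.3 gives (e). Interior estimates bound $u$ in $L^2H^2$ and $w$ in $L^2H^3$ away from $P$.

Let $\delta\le\rho$. Apply Lemma 4.3, rescaled, on the balls $B_\delta(p_j)$. On balls of radius $\delta/4$ centred in $\{r\ge\delta/2\}$, apply the interior Stokes estimate. Since $u\in L^\infty L^6$, we obtain
$$
\|U\|_\infty\le C\big(\delta^{1/2}\|g\|+\delta^{-1/2}\mathsf M+|\dot a|\big).
$$

*Step 3: the director.* We have $|BU|\le C\|U\|_\infty/r$ and $\|G\|_{L^6}\le C\|G\|_{H^1}$. Use the rescaled Lemma 4.2(b) and interior $W^{2,6}$ estimates on the same two families of balls. This gives
$$
\|y/r\|_\infty+\|\nabla y\|_\infty\le C\big(\delta^{1/2}\|G\|_{H^1}+\delta^{-1/2}\mathsf M+\|U\|_\infty\big).
$$
At each time choose
$$\delta=\frac{\rho\,\mathsf M}{\mathsf M+\|g\|+\|G\|_{H^1}} .$$
The last two estimates then bound $u$, $y/r$ and $\nabla y$ in $L^4L^\infty$.

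*Step 4: the rotation.* Near $p_j$, consider the radial function
$$k=\frac3{8\pi}\int_{\mathbb S^2}n\times w\,d\omega .$$
It satisfies $k(p_j,t)=b_j(t)$ and $k\in H^1H^1$. Since $\Lambda$ is self-adjoint and annihilates the fields $b\times n$, the first equation in (5.3) gives
$$
-\Delta k=\frac3{8\pi}\Big(\int_{\mathbb S^2}n\times G\,d\omega-\det(R_j^0)\,R_j^0\,\frac{\vartheta}{r}\Big).
$$
By Lemma 4.3, the right side lies in $L^2H^1$. The equation holds across $p_j$, because a point has zero capacity. Hence $k\in L^2H^3$ near $p_j$.

Cut $k$ off in space, extend it in time, and take the Fourier transform in time. The Gagliardo–Nirenberg inequality gives
$$
|\zeta|^{3/2}|\hat k(p_j,\zeta)|^2\le C\big(|\zeta|\,\|\hat k\|_{H^1}\big)^{3/2}\|\hat k\|_{H^3}^{1/2}.
$$
Integration in $\zeta$ shows that $b\in H^{3/4}$. Moreover $b(0)=0$, since $w_0\in K$.

Finally, $z=y-(\xi-\sum\chi_jb_j)\times n$, and the expression in parentheses vanishes on $P$. Lemma 5.1 therefore gives the remaining assertions. ∎

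## 6. Short time existence and uniqueness

### 6.1. The equations in moving coordinates

Let $x_j=p_j+a_j(t)$. We pull the unknowns back by $\Phi=\Phi_{a(t)}$, in the manner of Inoue and Wakimoto [10]:
$$
v=d\circ\Phi,\qquad\tilde u=(D\Phi)^{-1}u\circ\Phi .
$$
The field $\tilde u$ is divergence free. We multiply the momentum equation by $D\Phi^T$, so that the pressure term remains a gradient. For the rest of this section we write $u$ for $\tilde u$.

The director is represented as

$$
v=e^{\xi\times}\sigma(z),\qquad \sigma(z)=\frac{(4-|z|^2)n+4z}{4+|z|^2},\tag{6.1}
$$

where $z$ is a section of $E$ and $\xi$ is given by (5.1). The map $\sigma$ is the inverse stereographic projection onto $\mathbb S^2\setminus\{-n\}$. Its differential $\Gamma=D_z\sigma$ is conformal, with factor $4/(4+|z|^2)$. As before, $w=z+\xi\times n$. The initial value $w_0=\sigma^{-1}(d_0)$ belongs to $K$.

In what follows, $\mathsf F[\,\cdot\,]$ denotes any multilinear expression whose coefficients are smooth functions of $(x,z,\xi,a)$ that depend on $x$ only through $\omega$ when $r<\rho$. We write $\mathsf F^\circ$ if the coefficients vanish for $r<\rho$.

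**Lemma 6.1.** *For $T\le\rho^2$ and $|a|\le\rho$, system (1.1) is equivalent to (5.2) with*

$$
\begin{aligned}
f&=\mathcal N+\mathsf F[(z,\xi),\xi_t]+\mathsf F[(u,\dot a),q]+\mathsf F^\circ[a,\dot a],\\
h&=-B^*\mathcal N+\mathsf F[q,Lw-\mathcal N]+\mathsf F[(1,\dot a,u),(u,\nabla u)]+\mathsf F^\circ[a,(u_t,\nabla^2u)],\\
\mathcal N&=\mathsf F[q,q]+\mathsf F[(z,\xi),\Delta\xi]+\mathsf F^\circ[(1,q)]+\mathsf F^\circ[a,\nabla^2z].
\end{aligned}\tag{6.2}
$$

*Proof.* Define $\Theta_\alpha$ by $e^{-\xi\times}\partial_\alpha e^{\xi\times}=\Theta_\alpha\times$. Then $\Theta_\alpha=\partial_\alpha\xi+\mathsf F[\xi,\partial_\alpha\xi]$. Put $\mathcal R=\Gamma^{-1}e^{-\xi\times}$. The chain rule gives
$$
\mathcal Rv_t=w_t+\mathsf F[(z,\xi),\xi_t],\qquad \mathcal R\partial_iv=\partial_in+\mathsf F[q].\tag{6.3}
$$
We claim that
$$
\mathcal R\big(\tau(d)\circ\Phi\big)=-Lw+\mathcal N.\tag{6.4}
$$

For $r\ge\rho$ we have $\xi=0$. There the second order part of the left side is $\Delta z+\mathsf F^\circ[a,\nabla^2z]$, projected to $E$. All other terms are at most quadratic in $\nabla z$, so (6.4) holds.

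For $r<\rho$, the map $\Phi$ is a translation. Denoting by $\top$ the projection onto $\sigma^\perp$, we have
$$
e^{-\xi\times}\tau(v)=\tau(\sigma)+(\partial_i\Theta_i)\times\sigma+\big(2\Theta_i\times\partial_i\sigma+\Theta_i\times(\Theta_i\times\sigma)\big)^\top .
$$
We treat these terms in turn.

- By homogeneity, $\Gamma^{-1}\tau(\sigma)$ is the sum of $-(\nabla^E)^*\nabla^Ez$ and of terms $\mathsf F[\nabla z,\nabla z]$, $r^{-1}\mathsf F[\nabla z]$ and $r^{-2}\mathsf F$. It vanishes for $z=0$, and its linearization there is $-L$. Taylor's formula in $z$ gives $\Gamma^{-1}\tau(\sigma)=-Lz+\mathsf F[q,q]$.
- The second term contributes $\Delta\xi\times n=-L(\xi\times n)$, together with $\mathsf F[(z,\xi),\Delta\xi]+\mathsf F[q,q]$.
- Since $\xi$ is radial and $\partial_rn=0$, we have $\Theta_i\times\partial_i\sigma=\Theta_r\times\Gamma\partial_rz$. In particular, no term of size $|\nabla\xi|/r$ occurs, and the last bracket contributes only $\mathsf F[q,q]$.

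This proves (6.4).

The director equation is $v_t+(u-Y)\cdot\nabla v=\tau(d)\circ\Phi$, where
$$Y=(D\Phi)^{-1}\partial_t\Phi=X(\dot a)+\mathsf F^\circ[a,\dot a].$$
Applying $\mathcal R$ gives the formula for $f$.

By Lemma 2.1, the elastic force has components $-\partial_iv\cdot(\tau(d)\circ\Phi)$. By (6.3), (6.4) and the conformality of $\Gamma$, it equals
$$B^*(Lw-\mathcal N)+\mathsf F[q,Lw-\mathcal N].$$
The inertial and viscous terms become
$$
D\Phi^T\big(\partial_t+(u-Y)\cdot\nabla-\nu\Delta_a\big)(D\Phi\,u),
$$
where $\Delta_a$ is the Laplacian of the pulled back metric. This differs from $u_t-\nu\Delta u$ by terms of the last two types in $h$.

Both forms of the momentum equation hold in $H^{-1}_{\rm div}$. The director equation holds across $P$ if it holds on $M\setminus P$, since $d\in H^1$ and points have zero capacity. ∎

### 6.2. The fixed point argument

For $T\le\rho^2$, let $\mathcal B_T$ be the closed unit ball of $L^2(0,T;H^1)\times L^2(0,T;L^2)$, where the first factor consists of sections of $E$. Given $(f,h)\in\mathcal B_T$, extend it by zero and solve (5.2) with the initial data $(w_0,u_0)$. Let $\Psi(f,h)$ be the pair given by (6.2) on $(0,T)$.

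**Lemma 6.2.** *For small $T$, both the norm of $\Psi$ on $\mathcal B_T$ and its Lipschitz constant are at most $CT^{1/4}$.*

*Proof.* The bounds of Theorem 5.2 do not depend on $T$. In particular, $|a|\le CT^{1/2}\le\rho$ for small $T$.

The coefficients of $\mathsf F$ are bounded, and their $x$-derivatives are $O(1/r)$. Also, $\nabla(z,\xi)$ is bounded in $L^3$. By the inequalities of Hardy and Sobolev, the coefficients are multipliers on $H^1$ and on $L^2$. As multipliers, they depend in a Lipschitz way on $(z,\xi,a)\in H^2\times H^2\times\mathbb R^{3N}$.

Both $q$ and $u$ are bounded in $L^\infty H^1\cap L^4L^\infty$, and $\dot a$ is bounded in $L^4$. We have the product estimate
$$
\|\phi\phi'\|_{H^1}\le C\big(\|\phi\|_\infty\|\phi'\|_{H^1}+\|\phi\|_{H^1}\|\phi'\|_\infty\big).
$$
It bounds $\mathsf F[q,q]$, $\mathsf F[(u,\dot a),q]$, $\mathsf F^\circ[(1,q)]$ and $\mathsf F^\circ[a,\dot a]$ in $L^4H^1$. These terms are therefore $O(T^{1/4})$ in $L^2H^1$.

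The terms containing $\xi_t$ or $\Delta\xi$ are supported in $\{r\le\sqrt T\}$. Recall that $z$ vanishes on $P$ and that $\xi$ vanishes outside this set. So on this set
$$
\|(z,\xi)\|_{L^\infty}+\|\nabla(z,\xi)\|_{L^3}\le CT^{1/4}\|(z,\xi)\|_{H^2}.
$$
By Theorem 5.2(b), these terms are also $O(T^{1/4})$ in $L^2H^1$. The term $\mathsf F^\circ[a,\nabla^2z]$ is $O(T^{1/2})$ by Theorem 5.2(d). This settles $\mathcal N$ and $f$.

For $h$, we use
$$
\|B^*\mathcal N\|\le C\|\mathcal N\|_{H^1},\qquad 
\|\mathsf F[q,Lw-\mathcal N]\|\le C\big(\|q\|_\infty\|Lw\|+\|q\|_{L^3}\|\mathcal N\|_{L^6}\big).
$$
Both are $O(T^{1/4})$ in $L^2(0,T)$. The term $\mathsf F[(1,\dot a,u),(u,\nabla u)]$ is bounded in $L^4L^2$. The last term of $h$ is $O(T^{1/2})$, by parts (b) and (d) of Theorem 5.2.

Finally, the quantities in Theorem 5.2 depend linearly on the data. The same estimates, applied to one factor at a time, give the Lipschitz bound. ∎

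**Theorem 6.3.** *For small $T$, the map $\Psi$ has a unique fixed point in $\mathcal B_T$, and this fixed point defines a regular solution. Every regular solution with the same initial data agrees with it near $t=0$.*

*Proof.* The fixed point exists by Lemma 6.2, and it solves (1.1) by Lemma 6.1. Put $x_j=p_j+a_j$ and $R_j=e^{b_j\times}R_j^0$. Near $p_j$,
$$
v-R_j\omega=\big(e^{\xi\times}-e^{b_j\times}\big)n+e^{\xi\times}\big(\sigma(z)-n\big).\tag{6.5}
$$
Theorem 5.2 now gives (r₁) and (r₂).

Conversely, take any regular solution with these initial data. For small $t$, define $a_j=x_j-p_j$, and define $b_j$ by $R_j=e^{b_j\times}R_j^0$ with $b_j(0)=0$. Then $a\in H^1$ and $b\in H^{3/4}$. Let $\xi$ be given by (5.1).

By (r₁) and continuity in $L^2$, $v(t)$ converges uniformly to $d_0$ as $t\to0$. So (6.1) defines $z$ for a short time. From (6.5), (r₁) and Lemma 5.1 we obtain
$$
z\in L^\infty K,\qquad q,\,u\in L^\infty H^1\cap L^2L^\infty .
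$$
In particular, $W=w-Za\in L^\infty D(A)$.

Repeat the estimates of Lemma 6.2 with $L^2L^\infty$ in place of $L^4L^\infty$, using (r₂) for the terms $\mathsf F^\circ$. They no longer gain a power of $T$, but they show that the pair $(f,h)$ in (6.2) belongs to $L^2H^1\times L^2L^2$. The equations then give $W_t\in L^2L^2$ and $u_t\in L^2H^{-1}_{\rm div}$.

By the uniqueness in Theorem 5.2, $(w,a,u)$ is the solution of (5.2) with these data. On a sufficiently short interval, $(f,h)$ lies in the unit ball. There it is a fixed point of $\Psi$, so it agrees with the restriction of the fixed point found above. ∎

## 7. Proofs of the main theorems

**Proof of Theorem A.** Existence is contained in Theorem 6.3. Assertion (2) follows from Theorem 5.2 and (6.5).

For (1), let $t_0$ be the supremum of the times up to which two regular solutions agree. They agree at $t_0$ by continuity in $L^2$. By (r₁) and weak compactness, the common velocity at $t_0$ lies in $H^1$ and the common director is admissible. If $t_0$ were not the final time, Theorem 6.3 applied at $t_0$ would give a contradiction.

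For (3), note that $v_t\in L^2H^1$ by Theorem 5.2(b). Hence $\frac12\int|\nabla d|^2$, written in the moving coordinates, is absolutely continuous. Let $Y'=\partial_t\Phi\circ\Phi^{-1}$, which is divergence free. Differentiating $v$ and the pulled back metric, we get
$$
\frac d{dt}\,\frac12\int|\nabla d|^2=-\int\tau(d)\cdot(v_t\circ\Phi^{-1})-\int(\nabla d\odot\nabla d):\nabla Y' .
$$
Since $v_t\circ\Phi^{-1}=d_t+Y'\cdot\nabla d$, identity (2.1) shows that the right side equals
$$-\int\tau(d)\cdot d_t=-\int|\tau(d)|^2+\int\tau(d)\cdot(u\cdot\nabla d).$$
Testing the momentum equation with $u$ gives
$$
\frac d{dt}\,\frac12\int|u|^2=-\nu\int|\nabla u|^2-\int\tau(d)\cdot(u\cdot\nabla d).
$$
Adding the two identities proves (3). ∎

**Proof of Theorem B.** Near $p_j$, the map $\Phi$ is a translation, and $U(x,t)=u(x+a_j(t),t)-\dot x_j(t)$. The assertion is therefore Theorem 5.2(e). ∎

**Proof of Theorem C.** Put $u=0$ and delete the momentum equation. In Theorem 5.2, drop the second factor of $V_s$, so that the form becomes $\langle\hat LW,AW'\rangle$. Step 1 is otherwise unchanged.

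Now $U=-X(\dot a)$ is constant near each $p_j$. So $\|U\|_\infty\le C|\dot a|$ and $\vartheta=0$, and these two facts replace Lemma 4.3 in Steps 2–4. We obtain (a)–(d) of Theorem 5.2. Section 6 and the proof of Theorem A(1) then apply with the fluid terms removed. This gives existence and uniqueness.

Near $p_j$ we have $Lw=G+Z\dot a$ and $L(r^2Z\dot a)=-2Z\dot a$. Thus, for almost every $t$,
$$L\big(w+\tfrac12r^2Z\dot a\big)=G\in H^1 .$$
By Lemma 4.2(a),
$$
w=b_j\times n-\tfrac r2R_j^0\,\dot x_j^\perp+O(r^{3/2}).
$$
For almost every $t$, the field $\xi$ is radial and of class $H^3\subset C^{1,1/2}$. Hence $\xi=b_j+O(r^{3/2})$. Inserting both expansions in (6.1) gives the stated formula. ∎
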